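# Irreducibility and algebraic independence of the higher Painlevé transcendents of type $A^{(1)}_{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generic solution of the Noumi–Yamada system of type $A^{(1)}_{2n}$ is irreducible, for every $n\ge2$ and all parameters. For very general parameters every solution is irreducible, and all algebraic dependence among solutions comes from the extended affine Weyl group.

## 1. Results

Fix $n\ge2$ and put $N=2n+1$. Noumi and Yamada [1] proposed the following system of order $2n$ as a higher analogue of the fourth Painlevé equation:

$$f_j'=f_j\sum_{r=1}^n(f_{j+2r-1}-f_{j+2r})+\alpha_j\quad(j\in\mathbb Z/N),\qquad \sum f_j=t,\quad \sum\alpha_j=1.\tag{1}$$

It is equivalent to the periodic dressing chain [2]. The extended affine Weyl group $\widetilde{\mathsf W}$ acts on pairs $(\alpha,f)$. It is generated by rotation of the indices and by

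$$s_i:\quad \alpha_i\mapsto-\alpha_i,\qquad\alpha_{i\pm1}\mapsto\alpha_{i\pm1}+\alpha_i,\qquad f_{i\pm1}\mapsto f_{i\pm1}\pm\alpha_i/f_i .$$

It contains all translations of $\alpha$ by integer vectors of sum zero.

We answer two questions. Does (1) define new functions, or can it be solved by classical functions and equations of lower order? Is $\widetilde{\mathsf W}$ the only source of relations among its solutions?

**Previous results.** In order two, irreducibility is due to Nishioka and Umemura for $P_{\rm I}$ [3], and to Noumi–Okamoto and Umemura–Watanabe for $P_{\rm II}$ and $P_{\rm IV}$ [4]. See [5] for Galois-theoretic versions. Algebraic independence of solutions was proved by Nishioka for $P_{\rm I}$, and by Nagloo and Pillay for $P_{\rm II}$–$P_{\rm V}$ with very general parameters [6]. Freitag–Nagloo and Eagles–Nagloo [7] classified the relations within the $P_{\rm II}$ family.

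In higher order, the rational solutions of (1) are classified [8]. Liouville non-integrability is known for certain Sasano systems [9], and strong minimality is known for generic vector fields of large degree [10]. I know of no previous irreducibility theorem for (1) with $n\ge2$.

Solutions may lie in any differential field containing $\mathbb C(t)$. A solution is *generic* if it has transcendence degree $2n$ over $\mathbb C(t)$. Solutions are *independent* if the fields they generate are algebraically independent over $\mathbb C(t)$. We call $\alpha$ *very general* if $\alpha_1,\dots,\alpha_{2n}$ are algebraically independent over $\mathbb Q$.

**Theorem A.** *Let $\alpha$ be arbitrary and let $f$ be a generic solution of (1).*

1. *For every differential field $K\supset\mathbb C(t)$, $\operatorname{trdeg}K(f)/K$ is $0$ or $2n$.*
2. *Pairwise independent generic solutions are independent.*
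3. *$f$ lies in no finite tower of differential fields over $\mathbb C(t)$ whose steps are strongly normal or of transcendence degree less than $2n$.*

Thus $f$ cannot be obtained from linear equations, abelian functions and arbitrary algebraic differential equations of order less than $2n$.

**Theorem B.** *If $\alpha$ is very general, every solution of (1) is generic. Hence (1) is strongly minimal, and Theorem A applies to all its solutions.*

**Theorem C.** *Let $f$ and $\tilde f$ solve (1) with parameters $\alpha$ and $\beta$, where $\alpha$ is very general and $\beta$ is arbitrary. If they are not independent, then $(\beta,\tilde f)\in\widetilde{\mathsf W}\cdot(\alpha,f)$.*

*Moreover, any $m$ solutions in distinct $\widetilde{\mathsf W}$-orbits, each with a very general parameter, generate a field of transcendence degree $2nm$ over $\mathbb C(t)$. This holds in particular for $m$ distinct solutions of one very general system.*

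I do not treat the series $A^{(1)}_{2n+1}$, and I do not determine the exact set of exceptional parameters in Theorem B.

**Method.** We regard (1) as a perturbation of Mumford's integrable system, as suggested by Inoue and Yamazaki [11]. The main difficulty is that invariant subvarieties may have any codimension. An algebraic form of Whitham averaging forces such a subvariety to specialize through an equilibrium (§6). A Melnikov-type computation along solitons then determines it near that equilibrium (§7).

An *invariant set* is a Zariski closed set whose ideal is stable under the derivation. Components, intersections and singular loci of invariant sets are invariant, and derivations extend to normalizations [12]. Subscripts on polynomials in $\lambda$ denote coefficients.

## 2. The Lax form

This form goes back to [2]; see also [11]. The invertible substitution $f_j=w_j+w_{j+1}$ turns (1) into

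$$(w_j+w_{j+1})'=w_{j+1}^2-w_j^2+\alpha_j,\qquad\sum w_j=t/2.\tag{2}$$

Choose constants $\epsilon_j$ ($j\in\mathbb Z$) with $\epsilon_{j+1}=\epsilon_j-\alpha_j$. Put

$$\mathcal L(q)=\begin{pmatrix}0&1\\q&0\end{pmatrix},\qquad D(w,z)=\begin{pmatrix}w&1\\w^2+z&w\end{pmatrix},\qquad\Lambda=\mathcal L(\lambda).$$

Then $D(w,z)D(-w,z)=z$, and for constant $z$,

$$D'=\mathcal L(z+w^2+w')\,D-D\,\mathcal L(z+w^2-w').\tag{3}$$

Let $\mathcal M_n$ be the affine space of matrices $M=\begin{pmatrix}V&U\\W&-V\end{pmatrix}$, where $U,W$ are monic in $\lambda$ of degrees $n,n+1$ and $\deg V<n$. In the grading $\deg\lambda=2$, $\deg E_{12}=1$, $\deg E_{21}=-1$, these conditions say $\deg(M-\Lambda^N)\le N-2$.

Put $u=W_n-U_{n-1}$ and $F=V^2+UW$. On pairs $(P,M)$, with $P$ a polynomial of degree at most $n$, define a vector field $X=X_\hbar$ by

$$XP=\hbar U,\qquad XM=[\mathcal L(\lambda+u),M]+2\hbar PE_{21}.$$

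Explicitly,

$$XU=-2V,\qquad XV=W-(\lambda+u)U,\qquad XW=2(\lambda+u)V+2\hbar P.$$

It preserves $\mathcal X_Q=\{F-P^2=Q\}$ for each monic $Q$ of degree $N$.

Give $U_j,V_j,W_j,P_j$ the positive weights $N-1-2j$, $N-2j$, $N+1-2j$, $N-2j$. Scaling by $c$ multiplies $\hbar$ and the roots of $Q$ by $c^2$, and changes the vector field by a constant factor. The origin is the point $(0,\Lambda^N)$.

**Lemma 1.** *Let $Q=\prod_{j=1}^N(\lambda-\epsilon_j)$. If $w$ solves (2), then*

$$P+M=D(w_N,\lambda-\epsilon_N)\cdots D(w_1,\lambda-\epsilon_1)$$

*is a solution of $X_{1/2}$ on $\mathcal X_Q$ with $P_n=t/2$. Every such solution for which $P+M$ vanishes at no root of $Q$ arises in this way. For generic $w$, the $P_j,U_j$ with $j<n$ form a transcendence basis of $\mathbb C(w)$ over $\mathbb C(t)$.*

*Proof.* For $\mathsf T=P+M$ the equations read

$$\mathsf T'=\mathcal L(\lambda+u+\tfrac12)\mathsf T-\mathsf T\mathcal L(\lambda+u-\tfrac12).$$

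The first assertion follows from (3), since the product equals $\Lambda^N+(\sum w_j)\Lambda^{N-1}$ plus terms of degree at most $N-2$.

Conversely, $\ker\mathsf T(\epsilon_1)$ is a line stable under $d/dt-\mathcal L(\epsilon_1+u-\frac12)$. It is therefore spanned by a vector $(1,-w_1)$ with $w_1^2-w_1'=\epsilon_1+u-\frac12$. Thus $\mathsf T D(w_1,\lambda-\epsilon_1)^{-1}$ is polynomial, and by (3) it satisfies an equation of the same kind. After $N$ such divisions we reach a matrix $1+cE_{21}$. Its equation forces $c=0$ and closes the chain.

Finally, a point of $\mathcal X_Q$ at which $P_0,\dots,P_n,U_0,\dots,U_{n-1}$ are algebraically independent is the generic point of a component, because $P$ and $U$ determine $V$ and $W$ up to finitely many choices there. It is thus a solution, and it comes from some $w$, necessarily generic. ∎

## 3. Formal solutions

Let $\mathcal P=\bigcup_m\mathbb C((t^{-1/m}))$.

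**Lemma 2.**

(a) *The solutions of (2) in $\mathcal P$ correspond bijectively to the vectors $\sigma\in\{\pm1\}^N$ with $k=\sum\sigma_j>0$. We call $k$ the type. They have the form $w_j=\sigma_jt/(2k)+d_j/t+O(t^{-3})$, with coefficients polynomial in $\alpha$, and*

$$\sum d_j=0,\qquad\sigma_{j+1}d_{j+1}-\sigma_jd_j=\tfrac12(\sigma_j+\sigma_{j+1})-k\alpha_j.\tag{4}$$

(b) *The gauge class over $\mathcal P$ of the variational equation determines $k$. If $k=N-2$ and $\sigma_i=-1$, it also determines $N\epsilon_i-\sum_{j=1}^N\epsilon_j$ modulo $\mathbb Q$.*

(c) *For very general $\alpha$ there is no algebraic solution.*

(d) *If there is a rational solution of type $k$, then $k\alpha\in\mathbb Z^N$.*

*Proof.* (a) The coefficients $c_j$ of the highest power of $t$ satisfy $c_{j+1}^2=c_j^2$. Since $N$ is odd, $\sum c_j\neq0$. So that power is $t$, and $c_j=\sigma_j/(2k)$.

The variational equation is

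$$(v_j+v_{j+1})'=2w_{j+1}v_{j+1}-2w_jv_j,\qquad\sum v_j=0.$$

Its matrix has eigenvalues $2z$, where $z$ runs over the roots of

$$z^{-1}\Big(\prod(z+w_j)+\prod(z-w_j)\Big).\tag{5}$$

To leading order these eigenvalues are $\zeta t/k$, where

$$(\zeta^2-1)^{(N-k)/2}\big((\zeta+1)^k+(\zeta-1)^k\big)/\zeta=0.$$

None is zero, so the lower terms of $w$ exist and are unique, by recursion. The constant term of (2) gives (4).

(b) The leading eigenvalues are formal invariants [13, Ch. 3]. Exactly $N-k$ of the numbers $\zeta/k$ are real, so $k$ is determined.

If $k=N-2$, the root $\zeta=1$ is simple, and (5) shows that the corresponding eigenvalue is $-2w_i+O(t^{-2})$. The corresponding rank-one summand determines $d_i$ modulo $\mathbb Q$. By (4), $-d_i\equiv N\epsilon_i-\sum\epsilon_j$ modulo $\mathbb Q$.

(c) Suppose one of the series is algebraic for a very general $\alpha$. Then it is algebraic over $\mathbb Q(\alpha,t)$, and so are its derivatives in $\alpha$. Their specializations at any $\alpha^0$ are algebraic too: restrict an equation to a general line through $\alpha^0$ and divide by a power of the line's parameter.

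At $\alpha_j^0=(\sigma_j+\sigma_{j+1})/(2k)$ the solution is exactly $\sigma t/(2k)$. Differentiate in $\alpha$ there, in a direction for which the forcing term is an eigenvector of the variational equation. This gives an algebraic series $\varphi$ with $\varphi'=\omega t\varphi+1$ and $\omega\ne0$. But the only formal solution of this equation diverges.

(d) As in (a), finite poles are simple. The residues satisfy $c_{j+1}=-c_j$ or $c_{j+1}=c_j-1$. The composite of these $N$ maps is either translation by an odd integer, or $c\mapsto2m-c$ with $m\in\mathbb Z$. It fixes $c_1$, so all residues are integers. Hence $d_j\in\mathbb Z$, and (4) applies. ∎

## 4. The Mumford system

In this section $\hbar=0$, and $C$ is an algebraically closed field of characteristic zero. Let $\mathcal M_F\subset\mathcal M_n$ be a level set of $F$. Write $F=G^2F^\circ$, with $G$ monic and $F^\circ$ squarefree of degree $2g+1$. Let $\Sigma$ be the curve $y^2=F^\circ$ and $J$ its Jacobian.

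Mumford [14] identifies $\mathcal M_{F^\circ}\subset\mathcal M_g$ with $J\setminus\Theta$, using the divisor of points $p_i=(\lambda_i,-V(\lambda_i))$ with $U(\lambda_i)=0$. The field $X$ becomes translation invariant. For $j<g$, the form $\lambda^jd\lambda/y$ takes the value $-2\delta_{j,g-1}$ on $X$.

Let $A\subset J$ be the smallest abelian subvariety tangent to $X$, and put $a=\dim A$. Invariant subsets of $J$ are $A$-stable, and $a\ge1$ if $g\ge1$.

### Darboux transformations

Let $G(\mu)=0$ and $z=\lambda-\mu$. Define

$$\Delta_\mu:\mathcal M_{F/z^2}\times\mathbb A^1\to\mathcal M_F,\qquad(\tilde M,w)\mapsto D(w,z)\tilde MD(-w,z).$$

By (3), this map is equivariant if $Xw=w^2-\mu-\tilde u$. Moreover,

$$U=2w\tilde V-w^2\tilde U+\tilde W=z\tilde U+X(\tilde V-w\tilde U).\tag{6}$$

Where $U(\mu)\ne0$, it has the equivariant section

$$w=-V(\mu)/U(\mu),\qquad\tilde M=z^{-2}D(-w,z)MD(w,z).$$

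This $\tilde M$ is polynomial because $z^2\mid F$. If instead $U(\mu)$ vanishes on an invariant set, then so does $M(\mu)$, and we may divide $M$ by $z$.

**Lemma 3.** *Every nonempty invariant $Y\subset\mathcal M_F$ contains a nonempty invariant set of dimension at most $a$. If $g=0$, it contains the unique equilibrium $G\,\mathcal L(F^\circ)$.*

*Proof.* Induct on $\deg G$, taking $Y$ irreducible. If $G=1$, take a coset of $A$. If $U(\mu)=0$ on $Y$, divide by $z$.

Otherwise let $Y'$ be the closure of $\Delta_\mu^{-1}Y$ in $\mathcal M_{F/z^2}\times\mathbb P^1$. The vector field extends to this product and is transverse to $w=\infty$. By induction, the projection of $Y'$ contains an irreducible invariant $Y_1$ of dimension at most $a$.

Then $Y'\cap(Y_1\times\mathbb P^1)$ has dimension at most $a$, unless it is all of $Y_1\times\mathbb P^1$. In that case take the first Taylor coefficient of $\tilde M$ at $\mu$ that is not identically zero on $Y_1$. The locus where $(1,-w)$ is an eigenvector of this coefficient is a nonempty proper invariant subset, and we use it instead. Now apply $\Delta_\mu$ and take the closure.

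Finally, $XM=0$ means $M=U\mathcal L(\lambda+u)$, which gives the last assertion. ∎

### Reduction

Let $\mathbb K=\bigcup_mC((\pi^{1/m}))$. For a closed subset $Y$ of affine space over $\mathbb K$, let $\bar Y$ be the set of reductions of its integral points. It is the special fibre of the flat closure of $Y$. Thus it is the zero set of the reductions of the integral polynomials vanishing on $Y$. Reduction preserves invariance under vector fields with integral coefficients.

We use the following rescaling principle, in the spirit of Langton's semistable reduction.

**(R)** *If $Y\ne\emptyset$ and $\bar Y=\emptyset$, then after a weighted scaling by some $c$ with $|c|<1$, the reduction is nonempty and misses the origin.*

Indeed, the weighted norm $\|x\|=\max|x_i|^{1/\mathrm{wt}(x_i)}$ exceeds $1$ on $Y$. It attains its minimum: apply the maximum modulus principle [15] to $1/x_i$ on the affinoids $1\le\|x\|=|x_i|^{1/\mathrm{wt}(x_i)}\le r$ in $Y$. Scale this minimum to $1$.

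**Lemma 4.**

(a) *If $F$ is integral over $\mathbb K$, every nonempty invariant subset of $\mathcal M_F$ has an integral point.*

(b) *The projection of an invariant subset of $\mathcal X_Q$ to $P$-space is closed.*

(c) *Let $R$ be a reduced finite $C[\mathcal M_F]$-algebra with connected spectrum, to which $X$ extends. Then $\ker(X|R)=C$.*

*Proof.* (a) Otherwise (R) produces a nonempty invariant subset of $\mathcal M_{\lambda^N}$ missing the origin. This contradicts Lemma 3.

(b) A point in the closure of the image is the reduction of a $\mathbb K$-point of the image. Apply (a) to the fibre over that point.

(c) A nonconstant $h\in\ker X$ takes the value $1/\pi$ over $\mathbb K$. The image in $\mathcal M_F$ of this level set is invariant, so it has an integral point. Since $h$ is integral over $C[\mathcal M_F]$, we have $|h|\le1$ above that point, a contradiction. ∎

### The averaging obstruction

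Let $H=H^1_{\rm dR}(\Sigma)=H^1_{\rm dR}(J)$, with cup product $\langle\ ,\ \rangle$. For a polynomial $v$, let $[v]$ be the class of $v\,d\lambda/y$. Let $H_-$ be the kernel of restriction to $A$, and $H_+$ its orthogonal complement. Then $H=H_+\oplus H_-$. By functoriality, the Gauss–Manin operator $\nabla_\delta$ preserves both summands for every derivation $\delta$ of $C$. Put

$$S_+=\{v:\deg v\le g,\ [v]\in H_+\},\qquad S_-=\{v:\deg v<g,\ [v]\in H_-\}.$$

The space $S_-$ consists of the holomorphic forms on $J/A$. It has dimension $g-a$ and is Lagrangian in $H_-$. Its elements kill $X$, so they have degree at most $g-2$.

Polynomials of degree at most $g-2$ are orthogonal to those of degree at most $g$, as the residue at infinity shows. Hence the $H_-$-component of a polynomial of degree at most $g$ lies in $S_-$. Therefore

$$C[\lambda]_{\le g}=S_+\oplus S_-,\qquad\dim S_+=a+1.\tag{7}$$

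In particular, $S_+$ contains a polynomial of degree $g$.

Suppose $g\ge1$, and work on $\mathcal M_{F^\circ}$. Every linear form on $C[\lambda]_{\le g}$ equals $\langle\eta,\cdot\rangle$ for a differential $\eta$ regular away from infinity. The closed form $\tilde\eta=\sum\eta(p_i)$ represents its class on $J\setminus\Theta$. We claim that

$$\langle\eta,U\rangle\equiv-2\tilde\eta(X)\quad\text{modulo the image of }X.\tag{8}$$

The function $\chi=(y-V)/U$ satisfies $X\chi+\chi^2=\lambda+u$. Differentiating in $\lambda$ gives $U=2y\,\partial_\lambda\chi+X(U\partial_\lambda\chi)$. Hence

$$\langle\eta,U\rangle=\operatorname{Res}_\infty\Big(\big({\textstyle\int}\eta\big)\frac{U\,d\lambda}y\Big)\equiv-2\operatorname{Res}_\infty\chi\eta=2\sum_i\operatorname{Res}_{p_i}\chi\eta.$$

Since $\chi\,d\lambda$ has residue $-X\lambda_i$ at $p_i$, this proves (8).

We also use the following observation.

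**(I)** *Let $X$ be a translation-invariant vector field on an abelian variety, tangent to no proper abelian subvariety. A closed rational $1$-form $\beta$ with $\beta(X)\in C$ is translation invariant.*

Indeed, its Lie derivative along $X$ vanishes. So its coefficients in an invariant frame are first integrals, hence constants.

**Lemma 5.** *Let $\ell$ be a linear form on $C[\lambda]_{\le n}$. Suppose $\ell(U)\in XR$ for a nonzero finite $C[\mathcal M_F]$-algebra $R$ to which $X$ extends. Then $\ell(GS_+)=0$.*

*Proof.* By Lemma 3, the image of $\operatorname{Spec}R$ contains an irreducible invariant $Y$ of dimension at most $a$. Restrict to a component of its preimage dominating $Y$ and take the trace. This gives $\ell(U)\in X\,C(Y)$.

Remove the roots of $G$ one at a time. By (6), we obtain a solution $M^\circ\in\mathcal M_{F^\circ}(C(Y))$ with $U\equiv GU^\circ$ modulo the image of $X$. Its locus is $A$-stable and has dimension at most $a$. It is therefore a coset $A_0$ of $A$, and $C(Y)$ is finite over $C(A_0)$. A second trace gives $\ell(GU^\circ)\in X\,C(A_0)$. This finishes the case $g=0$.

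Otherwise write $\ell(G\,\cdot)=\langle\eta,\cdot\rangle$. By (8) and (I), $\tilde\eta|_{A_0}$ is an exact form plus an invariant form killing $X$. Since $H^1_{\rm dR}(A_0)$ injects into that of any dense open subset, $[\eta]\in H_-+[v]$ for some $v$ of degree at most $g-2$. Both terms are orthogonal to $S_+$. ∎

## 5. Proof of Theorem A

Let $K\supset\mathbb C(t)$ be an algebraically closed differential field, and let $w$ be a solution of transcendence degree $2n$ over $K$. Let $L_1,L_2$ be two copies of a finite extension of $K(w)$, and put $L=\operatorname{Frac}(L_1\otimes_KL_2)$.

**Proposition 6.** *Every differential field $E$ with $K\subsetneq E\subset L$ has transcendence degree at least $2n$ over $K$. If $E$ is stable under exchange of the two factors, its transcendence degree is at least $3n$.*

*Proof.* **Step 1: degeneration.** Adjoin a constant indeterminate $\pi$, and scale the two Lax solutions by $\pi$. For the derivation $\delta=\pi\,d/dt$, the resulting pairs $(P^{(i)},M^{(i)})$ solve $X_\hbar$ with

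$$\hbar=\pi^2/2,\qquad P_n^{(i)}=\pi t/2,\qquad Q\equiv\lambda^N\pmod\pi.$$

Let $C$ and $\kappa$ be the algebraic closures of $K(P^{(i)}_j)$ and $K(P^{(i)}_j,U^{(i)}_j)$, where $j<n$ and $i=1,2$. By Lemma 1, we may embed $L(\pi)$ in some $\kappa((\pi^{1/m}))$, treating both factors alike.

The $M^{(i)}$ are integral, as one sees by evaluating $V^2+UW=F$ at the roots of $U$. Their reductions are independent generic points $x_i$ over $C$ of the Jacobians $J_i$ of

$$y^2=F^{(i)}:=\lambda^N+\Big(\sum_{j<n}P_j^{(i)}\lambda^j\Big)^2.$$

The derivation $\delta$ extends termwise, preserves integrality, and induces the Mumford field $X$ on $\kappa$. For $c\in C$,

$$\delta c=\pi\,\partial c+\frac{\pi^2}2\sum_{i,\ j<n}\frac{\partial c}{\partial P_j^{(i)}}U_j^{(i)},\tag{9}$$

where $\partial$ extends the derivation of $K$ and kills the $P_j^{(i)}$.

**Step 2: the Jacobians.** The roots of $F^{(i)}$ are the numbers $-\zeta^{-2}$ with $\rho(\zeta)=1$, where $\rho=\sum_{j<n}(-1)^jP_j^{(i)}\zeta^{N-2j}$. This is a generic combination of $\zeta^3,\zeta^5,\dots,\zeta^N$.

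The nonzero critical points of $\rho$ are simple. Distinct critical points have distinct critical values, as one sees by differentiating in the coefficients of $\zeta^3$ and $\zeta^5$. So the monodromy group of $\rho$ is transitive and generated by transpositions and one $3$-cycle. These generators preserve each block of any nontrivial block system, so the group is primitive. It contains a transposition, so it is the symmetric group.

Since the overall scale of $\rho$ is an indeterminate, this is also the Galois group of $F^{(i)}$. Zarhin's theorem [16] says that a polynomial of degree at least $5$ with symmetric Galois group has a Jacobian with geometric endomorphism ring $\mathbb Z$. Thus $J_i$ is simple.

The $J_i$ have independent nonconstant moduli, so they are not isogenous. Hence (I) applies to $J_1\times J_2$. We deduce two facts.

(i) If $h\in\kappa$ and $Xh\in C$, then $h\in C$.

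(ii) No nonzero $C$-linear combination of the $U_j^{(i)}$, $j<n$, lies in $C+X\kappa$.

Traces and minimal polynomials reduce both to the field $C(J_1\times J_2)$. For (i), $dh$ is invariant and exact, hence zero. For (ii), write the combination as $\sum\langle\eta_i,U^{(i)}\rangle$. By (8) and (I), the classes $[\eta_i]$ are holomorphic, hence orthogonal to all polynomials of degree less than $n$.

**Step 3: the residue field of $E$ is not constant.** Let $\kappa_E$ be the residue field of $E(\pi^{1/m})$. The residue field of $L(\pi^{1/m})$ has transcendence degree $4n$ over $K$. Applying Abhyankar's inequality to both steps of $K\subset E\subset L$ gives $\operatorname{trdeg}\kappa_E/K=\operatorname{trdeg}E/K$.

Suppose $\kappa_E\subset C$. Among the valuation units $x=\sum x_e\pi^e$ of $E(\pi^{1/m})$, let $d\in(0,\infty]$ be the least exponent at which a coefficient outside $C$ occurs. For such a unit, $\delta x$ has positive valuation. Normalizing $\delta x$ to a unit shows that its coefficients with exponent at most $d$ lie in $C$.

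If $d<2$, choose $x$ with $x_d\notin C$. By (9), the coefficient of $\pi^d$ in $\delta x$ is $Xx_d$ modulo $C$. This contradicts (i).

If $d\ge2$, choose $x$ with $x_0\notin K$. The coefficient of $\pi^2$ in $\delta x$ is, modulo $C$,

$$Xx_2+\frac12\sum\frac{\partial x_0}{\partial P_j^{(i)}}U_j^{(i)}.$$

This contradicts (ii). Hence $\kappa_E\not\subset C$.

**Step 4: the residue field contains the moduli.** Let $\kappa'$ be the algebraic closure of $\kappa_E$, and let $C'=\kappa'\cap C$ be its field of constants. Then $\kappa'$ and $C$ are linearly disjoint over $C'$.

By Kolchin's theory [17], adjoining $(x_1,x_2)$ to $\kappa'C$ gives a strongly normal extension whose group is a subgroup of $J_1\times J_2$. By Step 3 this subgroup is proper. By Step 2 it has finite projection to some $J_i$. So $rx_i\in J_i(\kappa'C)$ for an integer $r>0$. In particular, $\operatorname{trdeg}\kappa'/C'\ge n$.

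There is thus a smooth projective $Y$ over $C'$, with $C'(Y)\subset\kappa'$, such that $Y_C$ dominates $J_i$. As a quotient of $\operatorname{Alb}(Y)_C$, the variety $J_i$ descends to $C'$, with its polarization. The map descends up to translation.

By Torelli's theorem, the curve has a model $y_1^2=F^*(\lambda_1)$ over $C'$, with $F^*$ monic and the same Weierstrass point at infinity. The roots of $F^{(i)}$ have sum zero. Normalizing $F^*$ likewise, we get $\lambda=c^2\lambda_1$ and $y=c^Ny_1$ for some $c\in C$.

The form $\lambda_1^{n-1}d\lambda_1/y_1=c\,\lambda^{n-1}d\lambda/y$ pulls back to a form on $Y$ defined over $C'$. Its value on $X$ is $-2rc$. So $c\in\kappa'\cap C=C'$, and $F^{(i)}\in C'[\lambda]$.

Hence $\operatorname{trdeg}C'/K\ge n$, which gives the bound $2n$. If $E$ is stable under exchange, $C'$ contains the coefficients of both $F^{(1)}$ and $F^{(2)}$, which gives $3n$. ∎

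We now use two standard facts about differentially closed fields.

* Every nonalgebraic stationary type of finite rank is nonorthogonal to a minimal type [18, Ch. 2, §5].
* A minimal type is either geometrically trivial, or nonorthogonal to the generic type of a strongly minimal commutative group, namely the constants or a Manin kernel. This is the Hrushovski–Sokolović trichotomy [19].

Apply the first fact to the generic type of (2). Over some $K$, there is a tuple $b\in\overline{K(w)}$ of minimal type. By Proposition 6, $w$ is algebraic over $K\langle b\rangle$. So the generic type is minimal, which is assertion 1.

If the type were not trivial, then over some $K$ the solution $w$ would be interalgebraic with a generic element $b$ of such a group. Take $L_1=K\langle w,b\rangle$ and $E=K\langle b_1+b_2\rangle$. This field is stable under exchange and has transcendence degree $2n$, contradicting Proposition 6. This proves assertion 2, and also orthogonality to the constants.

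For assertion 3, consider the step of a tower at which $f$ first becomes algebraic. By assertion 1, this step has transcendence degree at least $2n$. By orthogonality to the constants, it is not strongly normal. ∎

## 6. Degeneration of invariant subvarieties

From now on $\mathbb K$ has residue field $\mathbb C$. Let $0<|\hbar|<1$, let $Q$ be integral, and let $Z\subset\mathcal X_Q$ be $X_\hbar$-invariant. By Lemma 4(b), the projection of $\bar Z$ to $P$-space is closed.

Let $B$ be a component of this projection. Put $C=\overline{\mathbb C(B)}$, and let $P\in C[\lambda]$ be the generic point of $B$. We use the notation of §4 for $F=\bar Q+P^2$.

**Proposition 7 (averaging).** *For each $v\in S_+$ there is a derivation $\delta$ of $C/\mathbb C$ with $\delta P=Gv$. In particular, $\dim B\ge a+1$ and $\deg P=n$.*

*Proof.* After replacing $\pi$ by a root, we may assume that all data are defined over $\mathbb C((\pi))$. Let $R$ be the normalized coordinate ring of the flat closure of $Z$. After a further such replacement, $R/\pi$ is reduced, by Abhyankar's lemma. Write $\hbar$ as $\pi^m$ times a unit.

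Let $\mathcal O$ be the strict henselization of $\mathbb C[[\pi]][P_0,\dots,P_n]$ at the generic point of $B$. The derivation extends to $R\otimes\mathcal O$, with $X\varphi=\hbar\,d\varphi(U)$ for $\varphi\in\mathcal O$.

Since $B$ is a component of the projection, $(R\otimes\mathcal O)/\pi$ is a nonzero reduced finite $C[\mathcal M_F]$-algebra. Invert a lift of a primitive idempotent. We obtain a ring $R'$, without $\pi$-torsion, such that Lemma 4(c) applies to $R'/\pi$.

Let $\varphi\in\mathbb C[P_0,\dots,P_n]$ vanish on $B$. For $1\le j\le m$ we construct $\varphi_j\in\varphi+\pi\mathcal O$ such that $\varphi_j=\pi^jh_j$ in $R'$. Start with $\varphi_1=\varphi$. If $j<m$, the identity $\pi^jXh_j=\hbar\,d\varphi_j(U)$ gives $X\bar h_j=0$. So $\bar h_j\in C$. Lift it to $c\in\mathcal O$ and put $\varphi_{j+1}=\varphi_j-\pi^jc$.

For $j=m$, the same identity gives $d\varphi(U)\in X(R'/\pi)$. By Lemma 5, $d\varphi(GS_+)=0$. Thus $GS_+$ is tangent to $B$. The last assertions follow from (7). ∎

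**Proposition 8 (no escape to infinity).** *If $Z\ne\emptyset$, then $\bar Z\ne\emptyset$.*

*Proof.* By (R), it suffices to show that if $\bar Q=\lambda^N$ and $\bar Z\neq\emptyset$, then $\bar Z$ contains the origin. By Lemma 3, it suffices to show that $0\in B$. We prove that $B$ is stable under scaling.

Put

$$r=\big(\lambda\,\partial_\lambda P-\tfrac N2P\big)/G.$$

We have $\lambda\,\partial_\lambda F-NF=2PGr$, and $P$ does not vanish at nonzero roots of $G$. At zero, $P$, $G$ and $Gr$ have the same order. Thus $r$ is a polynomial of degree $g$ with $r(0)\ne0$.

Write $r=v_++v_-$ as in (7), and choose $\delta$ with $\delta P=Gv_+$. The function $\log\big((P+Gy)\lambda^{-N/2}\big)$ has $\lambda$-derivative $r/(\lambda y)$ and $\delta$-derivative $v_+/y$. Therefore

$$\delta(r/y)=\lambda\,\partial_\lambda(v_+/y).\tag{10}$$

Integration by parts gives $\nabla_\delta[r]=-[v_+]\in H_+$. Taking $H_-$-components gives $\nabla_\delta[v_-]=0$.

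So $\delta(v_-/y)\,d\lambda$ has a rational primitive. We may take it odd in $y$, and it has at most simple poles, located at the finite branch points. Thus

$$\delta(v_-/y)=\partial_\lambda(q/y),\qquad\deg q\le g.$$

Compare leading poles in this identity and in (10) at a root $e$ of $F^\circ$:

$$q(e)=-v_-(e)\,\delta e,\qquad r(e)\,\delta e=-e\,v_+(e).$$

The polynomial $qr-\lambda v_+v_-$ has degree at most $2g$ and vanishes at $2g+1$ points. Hence it is zero.

At a root $\mu$ of $r$, both $v_+v_-$ and $v_++v_-$ vanish, so $v_+(\mu)=0$. Consequently $\partial_\lambda$ lowers the order of $v_+/y$ in $\lambda-\mu$ by exactly one. The derivation $\delta$ lowers orders by at most one. By (10), $\operatorname{ord}_\mu v_+\ge\operatorname{ord}_\mu r$.

Thus $r$ divides $v_+$, hence also $v_-$. Since $\deg v_-<g$, we get $v_-=0$. Therefore

$$\delta P=Gr=-\tfrac12\sum(N-2j)P_j\lambda^j.$$

So the generator of scaling is tangent to $B$. ∎

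Now let $Q\in\mathbb C[\lambda]$ have algebraically independent coefficients, generating a field $k_0$ over $\mathbb Q$. Take $\hbar=\pi$.

**Proposition 9.** *If $Z$ is nonempty and defined over $k_0(\hbar)$, then $\bar Z$ contains every equilibrium of $X_0$ on $\mathcal X_Q$.*

*Proof.* By Proposition 8, a component $B$ exists. By Proposition 7, the field $\mathbb Q(P,Q)=\mathbb Q(P,G,F^\circ)$ has transcendence degree at least $N+a+1$. The polynomials $P$ and $G$ have $N-g$ free coefficients in total. So

$$\operatorname{trdeg}\mathbb Q(F^\circ)/\mathbb Q\ge g+a+1.\tag{11}$$

Suppose $a<g$, so that $a\ge1$. For any derivation $\delta$ of $C$ and any $v_\pm\in S_\pm$, we have $\langle[v_-],\nabla_\delta[v_+]\rangle=0$. Compute this pairing by residues, as in Rauch's variational formula. Infinity contributes nothing, because $\deg v_-\le g-2$. We obtain

$$\sum_{F^\circ(e)=0}\frac{v_+(e)v_-(e)}{\partial_\lambda F^\circ(e)}\,\delta e=0.$$

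The products $v_+v_-$ have degree less than $2g+1$. Comparing degrees shows that they span a space of dimension at least $(a+1)+(g-a)-1=g$. So the vectors $(\delta e)_e$ span a space of dimension at most $g+1$. This contradicts (11).

Hence $a=g$, and all $N+g+1$ free coefficients of $P,G,F^\circ$ are algebraically independent over $\mathbb Q$.

The projection of $\bar Z$ is defined over $k_0$. Its equations may therefore be written as polynomials over $\mathbb Q$ in the coefficients of $P$ and $Q$. By the independence just proved, they vanish identically under the substitution $Q=G^2F^\circ-P^2$. Specializing $F^\circ$, we see that they vanish whenever $Q+P^2$ is a linear polynomial times a square. Lemma 3 completes the proof. ∎

## 7. Proof of Theorem B

Suppose there is a non-generic solution with very general $\alpha$. Choose $\epsilon_1$ transcendental over $\mathbb Q(\alpha)$. Then $Q$ has algebraically independent coefficients, and $\mathcal X_Q$ has a nonempty $X_{1/2}$-invariant subset of dimension less than $N$.

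Let $d$ be the least dimension of such a subset. We have $d\ne0$ because $XP_n\ne0$. We have $d\neq1$ by Lemmas 1 and 2(c), since $Q$ has simple roots. Thus

$$1<d<N.\tag{12}$$

By scaling and the Lefschetz principle, $d$ is also the least such dimension for $X_\hbar$ over $\overline{k_0(\hbar)}$, for any $Q$ with algebraically independent coefficients. Take the union $Z$ of the $k_0(\hbar)$-conjugates of an irreducible invariant set of dimension $d$. It is equidimensional. It is also **smooth**, because its singular locus is invariant and has smaller dimension.

We choose $Q$ as follows. Let $\mu_1,\dots,\mu_n,u$ and the $n+1$ coefficients of a polynomial $P^e$ be algebraically independent complex numbers. Put

$$G=\prod(\lambda-\mu_j),\qquad Q=(\lambda+u)G^2-(P^e)^2.$$

Every monic polynomial $\prod(\lambda-\epsilon_j)$ has this form: take $P^e+zG=\prod(z+\sqrt{\epsilon_j+u})$ with $z^2=\lambda+u$. So our $Q$ has algebraically independent coefficients. By Proposition 9, $\bar Z$ contains the equilibrium

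$$e=(P^e,\ G\,\mathcal L(\lambda+u)).$$

### Coordinates at the equilibrium

Let $(\hat{\mathcal O},\mathfrak m)$ be the completed local ring of $\mathcal X_Q\times\mathbb A^1_\hbar$ at $(e,0)$. Let $\tilde\mu_j$ be the critical point of $F=Q+P^2$ near $\mu_j$. Put

$$s=P_n-P_n^e,\qquad\phi_j=F(\tilde\mu_j).$$

These are local coordinates on $P$-space, since $d\phi_j=2P^e(\mu_j)\,dP(\mu_j)$ at $P^e$.

At $e$, the matrix $\partial_\lambda M(\tilde\mu_j)$ is a nonzero multiple of $\mathcal L(\mu_j+u)$. Diagonalize it over $\hat{\mathcal O}$ as $\operatorname{diag}(h_j,-h_j)$, where $h_j(e)\neq0$. Since $\operatorname{tr}(M\partial_\lambda M)=\partial_\lambda F$, in the same basis we have

$$M(\tilde\mu_j)=\begin{pmatrix}0&x_j\\y_j&0\end{pmatrix},\qquad\phi_j=x_jy_j.$$

We claim that $\hat{\mathcal O}=\mathbb C[[\hbar,s,x,y]]$. A tangent vector to $\mathcal X_Q$ at $e$ satisfies $G\mid\dot F=2P^e\dot P$, so $\dot P=\dot sG$. If it kills $s,x,y$, then $\dot P=0$ and $G\mid\dot M$. The degree bounds give $\dot U=\dot V=0$, and then $\dot F=0$ gives $\dot W=0$. Since $\mathcal X_Q$ is defined by $N$ equations in $2N$ variables, the claim follows.

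Modulo $\hbar$, the Lax equation gives

$$Xx_j=\Omega_jx_j,\qquad Xy_j=-\Omega_jy_j,\qquad\Omega_j(e)=\omega_j:=2\sqrt{\mu_j+u}.$$

The $\omega_j$ are linearly independent over $\mathbb Q$. The generalized eigenspaces of $X$ on the rings $\hat{\mathcal O}/\mathfrak m^l$ therefore define a $\mathbb Z^n$-grading, in which weight $\nu$ means eigenvalue $\sum\nu_j\omega_j$. Every $X$-stable ideal is homogeneous. The functions $\hbar$ and $s$ have weight zero.

Let $\xi_j,\eta_j$ be the components of $x_j,y_j$ with eigenvalues $\omega_j,-\omega_j$. The ideals $(\hbar,x_j)$ and $(\hbar,y_j)$ are stable, so $\xi_j,\eta_j$ are unit multiples of $x_j,y_j$ modulo $\hbar$. Also, $\phi_j$ has weight zero modulo $\hbar$. After multiplying $\eta_j$ by a unit of weight zero, we have

$$\hat{\mathcal O}=\mathbb C[[\hbar,s,\xi,\eta]],\qquad I_j:=\xi_j\eta_j\equiv\phi_j\pmod{\hbar\mathfrak m}.\tag{13}$$

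Here the error lies in $\hbar\mathfrak m$ because both sides lie in $\mathfrak m^2$.

Let $\mathcal D$ be the set of $\mathbb K$-points of $\mathcal X_Q$ reducing to $e$. It is the open unit polydisc with coordinates $s,\xi,\eta$, and elements of $\hat{\mathcal O}$ converge on it. The nonempty set $Z\cap\mathcal D$ is the zero set of a homogeneous ideal $\mathfrak a\subset\hat{\mathcal O}$, that of the flat closure of $Z$.

### Solitons shift the actions

Put $c_j=4P^e(\mu_j)h_j(e)\neq0$. The symbol $o(\hbar)$ denotes an element of absolute value less than $|\hbar|$.

**Lemma 10.** *Let $p\in Z\cap\mathcal D$. Up to $o(\hbar)$, each of the following changes of $(s,I_1,\dots,I_n)(p)$ is realized by another point of $Z\cap\mathcal D$.*

(a) *Add $c\hbar$ to $s$, for any $c\in\mathbb C$.*

(b) *Let $T$ be a set of indices. For each $j\in T$, let $z_j\in\{\xi_j,\eta_j\}$ satisfy $z_j(p)\ne0$. For all $j\in T$, add $c_j\hbar$ to $I_j$ if $z_j=\xi_j$, and add $-c_j\hbar$ if $z_j=\eta_j$.*

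*Proof.* Re-embed $Z$ using the additional polynomial coordinate $\Pi=(P-P(p))/\hbar$. Let $Y$ be the resulting reduction. It is invariant, with $X\Pi=U$.

A point $(e,\Pi)\in Y$ lifts to a point of $Z\cap\mathcal D$. By (13), at this point $s$ has changed by $\hbar\Pi_n$ and $I_j$ by $2\hbar P^e(\mu_j)\Pi(\mu_j)$, up to $o(\hbar)$.

The set $Y$ contains $(e,0)$, hence its orbit $(e,cG)$. This proves (a).

For (b), let $\Gamma$ be the formal coordinate subspace on which all coordinates, including $\hbar$, vanish except the $z_j$ with $j\in T$. It is invariant, and its only first integrals are constants. Let $\Gamma^*$ be the subspace obtained by exchanging $\xi$ and $\eta$.

Write $P=P^{[0]}+\hbar P^{[1]}$, where $P^{[0]}$ is the part of weight zero. Define a homomorphism

$$\hat{\mathcal O}\to\mathbb C[[z]][z_j^{-1}:j\in T][[\hbar^{1/m}]]$$

for suitable $m$, as follows. For $j\in T$, keep $z_j$ as a variable and send its partner to $I_j(p)/z_j$. Send the other coordinates to their values at $p$.

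A homogeneous function goes to its value at $p$ times a Laurent monomial in the $z_j/z_j(p)$. So this homomorphism kills $\mathfrak a$, and sends $\Pi$ to the image of $P^{[1]}-P^{[1]}(p)$. Since $P^{[1]}$ has no constant term, reduction shows that $Y$ contains the graph of $\Pi=P^{[1]}|_\Gamma$. Taking the parts of nonzero weight in $XP=\hbar U$, we find that on $\Gamma$,

$$X\Pi=U-G,\qquad\Pi(e)=0.\tag{14}$$

On $\Gamma$ we have $P=P^e$, since $s=\phi_j=0$. For $j\notin T$ the matrix $M(\mu_j)$ is zero, and for $j\in T$ it is nonzero and nilpotent. In the latter case the eigenvalue of $\partial_\lambda M(\mu_j)$ on its kernel is the rational function

$$\theta_j=\Big(\partial_\lambda V-\frac VU\,\partial_\lambda U\Big)(\mu_j).$$

It equals $\pm h_j$ on $\Gamma$ and $\mp h_j$ on $\Gamma^*$, with the upper sign when $z_j=\xi_j$. Differentiating, and using $F(\mu_j)=\partial_\lambda F(\mu_j)=0$, gives $X\theta_j=-U(\mu_j)$. So (14) yields

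$$\Pi_n=0,\qquad\Pi(\mu_j)=0\quad(j\notin T),\qquad\Pi(\mu_j)=\pm h_j(e)-\theta_j\quad(j\in T).\tag{15}$$

The germs $\Gamma$ and $\Gamma^*$ have the same Zariski closure. To see this, divide $M$ by $\prod_{j\notin T}(\lambda-\mu_j)$. Both germs then lie in $\mathcal M_{F_T}$, where $F_T=(\lambda+u)\prod_{j\in T}(\lambda-\mu_j)^2$. They lie in the open part where the upper right entry has distinct roots. This part is the image of an open subset of the $|T|$-th power of the irreducible curve $y^2=F_T$. It is therefore irreducible of dimension $|T|$, which is the dimension of both germs.

Hence $Y$ also contains the graph of (15) over $\Gamma^*$. At the centre of $\Gamma^*$ this gives a point $(e,\Pi)$ with $\Pi(\mu_j)=\pm2h_j(e)$ for $j\in T$. This proves (b). ∎

### Conclusion

The *support* of $p\in\mathcal D$ is the set of $j$ with $(\xi_j,\eta_j)(p)\ne(0,0)$. Let $\mathcal D_T$ be the coordinate subspace of points with support contained in $T$.

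Let $T$ be a maximal support occurring on $Z\cap\mathcal D$. We claim that $\mathcal D_T\subset Z$.

Start from a point with support $T$. Apply Lemma 10(b) to those $j\in T$ for which $|I_j|<|\hbar|$. This gives a point $p$ with $|I_j(p)|\ge|\hbar|$ for all $j\in T$. Both signs are now available in Lemma 10(b). For each $j\in T$, choose a sign such that $|I_j(p)\pm mc_j\hbar|\ge|\hbar|$ for all integers $m\ge0$.

Repeated use of Lemma 10 gives points of $Z\cap\mathcal D$ with

$$s=s(p)+m_0\hbar+o(\hbar),\qquad I_j=I_j(p)\pm m_jc_j\hbar+o(\hbar)\quad(j\in T),$$

for all nonnegative integers $m_0,m_j$. By maximality, all these points have support exactly $T$.

A homogeneous element of $\mathfrak a$ restricts on $\mathcal D_T$ to a monomial times a power series $\psi(\hbar,s,(I_j)_{j\in T})$. This $\psi$ vanishes at all the points just constructed. Substitute $s=s(p)+\hbar\zeta_0$ and $I_j=I_j(p)+\hbar\zeta_j$. Then $\psi$ becomes a series in a root of $\hbar$, with coefficients polynomial in $\zeta$. Its first nonzero coefficient would vanish on a Zariski dense set. So $\psi=0$, which proves the claim.

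Thus $Z\cap\mathcal D$ is a union of subspaces $\mathcal D_T$, all passing through the centre of $\mathcal D$. Since $Z$ is smooth, it is a single $\mathcal D_T$.

Every permutation of the $\mu_j$ extends to an automorphism of $\mathbb C$ fixing $P^e$ and $u$. Acting on coefficients, this automorphism preserves $Z$, $e$ and $X$. It permutes the subspaces $\mathcal D_T$ accordingly, because $\mathcal D_T$ is cut out by the generalized eigenfunctions with eigenvalues $\pm\omega_j$, $j\notin T$.

Hence $T$ is empty or contains all indices. So $d=1$ or $d=N$, contradicting (12). ∎

## 8. Proof of Theorem C

Formal solutions at infinity are used for a similar purpose by Eagles and Nagloo [7]. Specialization to parameters with rational solutions follows an idea of Nagloo and Pillay [6].

Let $w,\tilde w$ be dependent solutions with parameters $\alpha,\beta$. By Theorems A and B, $w$ is generic and algebraic over $\mathbb C(\tilde w)$. So $\tilde w$ is generic too, and the two fields have the same algebraic closure $L$. Both variational equations describe the differential module $\Omega_{L/\mathbb C(t)}$, so they are gauge equivalent over $L$.

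By Theorem B, each formal solution with parameter $\alpha$ is generic. It is therefore the image of $w$ under a differential embedding $L\to\mathcal P$. The image of $\tilde w$ is then a formal solution with the same invariants in Lemma 2(b).

There is only one formal solution of type $N$. Hence:

**(U)** *$\tilde w$ is the only generic solution with parameter $\beta$ in $L$. In particular, $\beta=\alpha$ implies $\tilde w=w$.*

Next use the $N$ formal solutions of type $N-2$. The numbers $N\epsilon_i-\sum\epsilon_j$ are distinct modulo $\mathbb Q$. By Lemma 2(b), the corresponding numbers for $\beta$ are a permutation of these modulo $\mathbb Q$. The reflections $s_1,\dots,s_{N-1}$ generate all permutations of the $\epsilon_i$. After transforming $(\alpha,w)$, we may assume that

$$\beta=\alpha+\nu,\qquad\nu\in\mathbb Q^N.$$

By (U), $\tilde w$ is fixed by $\operatorname{Gal}(L/\mathbb C(w))$, and then by $\operatorname{Aut}(\mathbb C/\mathbb Q(\alpha))$. So $\tilde w=\Phi(\alpha,w)$, with $\Phi$ rational over $\mathbb Q$. Choose a nonzero polynomial $q(\alpha,w)$ such that $\Phi$ is regular, and étale in $w$, wherever $q\ne0$.

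By Theorem B, the derivatives $q,q',q'',\dots$ along (2) generate the unit ideal of $\mathbb Q(\alpha)[w]$. Therefore, for all $\alpha^0$ outside a hypersurface, $q$ vanishes identically on no solution with parameter $\alpha^0$. Choose such an $\alpha^0\in\mathbb Z^N$.

There is a rational solution of type $1$ with parameter $\alpha^0$. To obtain it, start from $f=(t,0,\dots,0)$ with parameter $(1,0,\dots,0)$ and apply generators of $\widetilde{\mathsf W}$. Omit $s_i$ whenever $\alpha_i=0$, since it then fixes the parameter. Otherwise $f_i\ne0$, so $s_i$ is defined and étale along the solution, and it preserves the type.

For the same reason, $\Phi$ maps this solution to a rational solution of type $1$ with parameter $\alpha^0+\nu$. By Lemma 2(d), $\nu\in\mathbb Z^N$. A translation in $\widetilde{\mathsf W}$ now reduces us to $\beta=\alpha$, and (U) gives $\tilde w=w$. This proves the first assertion.

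For one very general $\alpha$, distinct solutions are pairwise independent by (U). They are therefore independent, by Theorem A.

For several parameters, apply $\widetilde{\mathsf W}$ so that any two parameters are equal or inequivalent. By the first assertion, the generic types for inequivalent parameters are weakly orthogonal. For geometrically trivial minimal types this implies orthogonality [18, Cor. 2.5.5]. Independent families realizing pairwise orthogonal types are jointly independent. This proves the remaining assertions. ∎
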